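\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bbC}{\mathbb C}\newcommand{\bbQ}{\mathbb Q}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}\newcommand{\bbT}{\mathbb T}\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cO}{\mathcal O}\newcommand{\cY}{\mathcal Y}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
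\newcommand{\cV}{\mathcal V}\newcommand{\SP}{\mathbf{SP}}\newcommand{\oQ}{\overline Q}
\newcommand{\trop}{\mathrm{trop}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\TV}{TV}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title[Twistor deformations and moduli of Calabi-Yau pairs]{Twistor deformations, theta functions and moduli of symplectic Calabi-Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hacking, Keel and Yu conjectured that the stable pair compactification of a moduli space of polarized log Calabi-Yau pairs with maximal boundary is finitely covered by a complete toric variety. Alexeev, Arg\"uz and Bousseau proved this for surfaces. We prove it in every dimension for pairs with a logarithmic symplectic form, allowing dlt singularities, and for smooth pairs whose deformations are generated by a Poisson bivector. The proof uses neither a mirror nor a toric model. The torus comes from twistor deformations of stable degenerations, and the theta functions come from a Frobenius splitting of the total space of the family.
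\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

Let $\SP$ be the coarse moduli space of stable pairs $(X,E+\epsilon\Theta)$ with $K_X+E\sim_\bbQ0$ and $0<\epsilon\ll1$. For fixed dimension and volume of $\Theta$ it is projective and independent of $\epsilon$ \cite{KX20,Bi}. This paper concerns the following conjecture.

\begin{conjecture}[{Hacking-Keel-Yu \cite[1.1, 1.2]{HKY}}]\label{conj}
Consider triples $(X,E,\Theta)$ in which $X$ is a smooth connected complex projective variety, $E$ is a simple normal crossing (snc) anticanonical divisor having a $0$-stratum, and $\Theta$ is an ample divisor missing the $0$-strata. Let $Q$ be a connected component of their moduli space and $\oQ$ its closure in $\SP$. Then $Q$ is unirational, and $\oQ$ is the image of a finite morphism from a complete toric variety.
\end{conjecture}

Given a bivector $\pi\in H^0(X,\wedge^2T_X(-\log E))$, contraction with first Chern classes defines
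\[\pi^\sharp\colon\Pic(X)\otimes\bbC\longrightarrow H^1(X,T_X(-\log E)).\]
We call $(X,E)$ \emph{log symplectic} if it has a non-degenerate logarithmic $2$-form.

\begin{theorem}\label{thm:smooth}
Conjecture \ref{conj} holds if some member of $Q$ is log symplectic. More generally, it holds if some member has a bivector $\pi$ for which $\pi^\sharp$ is surjective.
\end{theorem}

In higher dimensions the minimal model program produces dlt compactifications rather than snc ones, so we allow singularities. By a \emph{maximal pair} we mean a projective $\bbQ$-factorial dlt pair $(X,E)$ such that $E$ is reduced, $K_X+E\sim0$, and $E$ has a $0$-stratum. Forms and bivectors on such a pair are understood to be defined on its snc locus.

\begin{theorem}\label{thm:dlt}
Consider the irreducible closed subvarieties of $\SP$ whose geometric generic point is a log symplectic maximal pair with a Cartier divisor $\Theta$. If $\oQ$ is maximal among these, then $\oQ$ is the image of a finite morphism from a projective toric variety.
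\end{theorem}

Every maximal pair of dimension two is log symplectic. In every even dimension there are the cluster varieties of \cite{GHKb} with non-degenerate skew form. There are also the Hilbert schemes of points on a log Calabi-Yau surface $(S,D)$ with maximal boundary: here one takes a $\bbQ$-factorial dlt modification of $S^{[m]}$, with the boundary induced by $D$.

Both theorems follow from a more precise statement. It produces the family over a torus and the basis of sections predicted in \cite{HKY}, though without their enumerative interpretation.

\begin{theorem}[see Theorem \ref{thm:main}]
In either situation there are a torus $T$, a polarized pair $(X,E,L)$ over the generic point of $T$, and a basis $\theta_1,\dots,\theta_N$ of $H^0(X,L)$, such that
\[T\times\Gm^N\dashrightarrow\oQ,\qquad(\tau,a)\longmapsto\Big(X_\tau,\ E_\tau+\epsilon\,\big\{\textstyle\sum a_i\theta_i=0\big\}\Big)\]
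factors through a finite surjective morphism from the toric variety of a lattice polytope.
\end{theorem}

\begin{remark}
The toric case of Conjecture \ref{conj} follows from \cite{Al}. The paper \cite{HKY} treats del Pezzo surfaces with a cycle of $(-1)$-curves, and \cite{AAB} treats all surfaces, including log canonical ones. These two papers realize the family as a mirror family; see \cite{KWY} for that program in higher dimensions. We work on the moduli space directly, which gives a new proof for smooth surfaces as well.

We do not prove Conjecture \ref{conj} in general. Our hypothesis forces $\Gr_F^{n-1}H^n(X\setminus E)$, with $n=\dim X$, to have weight $2n-2$. This excludes, for example, the blowup of a toric threefold along a curve of positive genus in its boundary.
\end{remark}

\begin{remark}
Twistor deformations of Poisson schemes are due to Kaledin \cite[\S4.2]{Ka}; see also Namikawa \cite{Na} and Hitchin \cite{Hi}. Our period map extends the one for surfaces in \cite{GHKa}, and a local Torelli theorem for log symplectic manifolds is proved in \cite{MPS}. Blum and Liu \cite{BL} construct valuatively independent bases for Calabi-Yau pairs over $\bbC$ and over $\bbC(\!(t)\!)$. We need such a basis over a whole torus. We follow their reduction to the freeness of a Rees module, and prove freeness by Frobenius splitting. The final step, showing that a stable limit is controlled by the tropicalization of an arc, is in the spirit of Alexeev-Engel \cite{AE}.
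\end{remark}

Here is an overview of the proof. In the toric case $\Theta$ is defined by $\sum a_mz^m$. Multiplying the $a_m$ by units deforms any stable degeneration to another one, and this is why the compactification is toric. For a general pair we need two things: a way to move the pair itself within a degeneration, and a substitute for the monomials.

The bivector provides the first. It extends to every stable model $Y$ over $k[[t]]$ (Section \ref{sec:models}). Regluing $Y$ by Hamiltonian flows deforms it over $k[[t,u]]$, however singular $Y$ is (Section \ref{sec:twistor}). The periods of this family are those of $Y$ multiplied by $e^{u\lambda}$. It follows that the period map has no ramification, so the marked pairs are birationally parametrized by a torus $T$ (Section \ref{sec:torus}).

The total space over $T$ carries a logarithmic volume form. From it we construct a basis $\theta_i$ which diagonalizes every valuation along which that form has a simple pole (Section \ref{sec:theta}). Finally, successive twistor deformations carry any arc to a monomial valuation. They show that the $\theta_i$ diagonalize every stable model, and that the moduli map has only monomial indeterminacy (Section \ref{sec:extension}).

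\section{Logarithmic forms and stable models}\label{sec:models}

In this section we show that a suitably normalized bivector extends to every stable degeneration. All fields contain $\bbC$, except in the proof of Lemma \ref{lem:finite}.

\begin{notation}\label{nota}
Let $(X,E)$ be a projective dlt pair of dimension $n$, with $E$ reduced, $K_X+E\sim0$, and a chosen $0$-stratum $p$. Write $X^\circ$ for the snc locus and $U=X^\circ\setminus E$. Let $\Omega$ be the generator of $\omega_X(E)$ with residue $1$ at $p$, for a fixed ordering of the branches. The fiber of $T_X(-\log E)$ at $p$ is then canonically $\bbC^n$, so logarithmic forms and polyvectors have a \emph{value} at $p$. Contraction with $\Omega$ identifies polyvectors with forms.
\end{notation}

We use the following facts, see \cite[4.19, 4.40]{Ko13} and \cite[Proposition 19]{KX16}. The variety $X$ is rationally connected. Each stratum, with its different, is again a pair as in Notation \ref{nota}. Each $1$-stratum is a $\bbP^1$ containing exactly two $0$-strata, and the union of the $1$-strata is connected.

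Since the differents are reduced, $X^\circ$ contains the codimension one points of each component of $E$. If $X$ is $\bbQ$-factorial, it also contains the $1$-strata (cf.\ \cite[\S4]{NXY}). Indeed, near a point of a $1$-stratum $C$, the quasi-\'etale cover that makes the components of $E$ Cartier is snc. Its group acts faithfully on the preimage of $C$, so it is trivial, because the different on $C$ has no fractional part.

\begin{lemma}\label{lem:forms}
The following hold:
\begin{enumerate}
\item Logarithmic forms extend with logarithmic poles to any log resolution, and are closed.
\item A logarithmic form or polyvector that vanishes at all $0$-strata is zero. If $X$ is $\bbQ$-factorial, vanishing at $p$ suffices.
\item Every logarithmic bivector $\pi$ is Poisson, and its Hamiltonian vector fields preserve $\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extension is \cite[Theorem 1.5]{GKKP}, and closedness is \cite[3.2.14]{De}.

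For (2), the residues of the form along the components of $E$ vanish by induction on $n$. A rationally connected variety of klt type has no reflexive forms of positive degree \cite[Theorem 5.1]{GKKP}, so the form is zero. On a $1$-stratum contained in $X^\circ$, the bundle $T_X(-\log E)$ is an extension of $\cO$ by $\cO^{n-1}$, hence trivial. So vanishing propagates from one $0$-stratum to the next.

For (3), put $\alpha=\iota_\pi\Omega$. Then $\iota_{[\pi,\pi]}\Omega=\pm d\,\iota_{\pi\wedge\pi}\Omega\pm2\iota_\pi d\alpha=0$ by (1). The contraction of $\Omega$ with the Hamiltonian field of $f$ is the closed form $\pm df\wedge\alpha$.
\end{proof}

Let $k$ be algebraically closed, $R=k[[t]]$ and $K=k(\!(t)\!)$. The klt minimal model program and Kawamata-Viehweg vanishing are available over $R$ by \cite{LM,Mu}.

\begin{construction}\label{con:model}
Let $(X,E)$ be a pair over $K$ which is geometrically a maximal pair, with its strata and Picard group defined over $K$. Let $L$ be an ample line bundle, and let $s\in H^0(X,L)$ have zero divisor $\Theta$ missing the $0$-strata.

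After a finite extension of $K$, these data extend to a stable family $(Y^c,E+\epsilon\Theta)$ over $R$, with $K_{Y^c}+E\sim_\bbQ0$ and $\Theta$ an ample $\bbQ$-Cartier divisor \cite{KX20}. The vertical part of the divisor of $\Omega$ is numerically trivial, hence a multiple of the reduced fiber $Y^c_0$. Taking the residue along $p$ shows that it is zero.

Since $(Y^c,E+Y^c_0)$ is log canonical, all log canonical centers of $(Y^c,E)$ meet $X$. Thus $(Y^c,E)$ is dlt and has a small $\bbQ$-factorialization $Y\to Y^c$, which is an isomorphism over $X$. We call $Y$ a \emph{model of $s$}, and we put
\[N(s)=s\cdot H^0(Y,\cO_Y(\Theta))\subset H^0(X,L).\]
This lattice consists of the $s'$ with $v(s'/s)\ge0$ for the valuations $v$ of all components of $Y_0$.

We have
\begin{equation}\label{eq:vanishing}
H^i(Y,\cO_Y(m\Theta))=0\qquad\text{for }i>0,\ m\ge0.
\end{equation}
For $m=0$ this holds because $Y^c_0$ is Du Bois \cite{KK}, $H^i(X,\cO_X)=0$, and $Y$ and $Y^c$ have rational singularities. For $m>0$ it follows from Kawamata-Viehweg vanishing, since $\Theta$ is nef and is $\bbQ$-linearly equivalent to the sum of an ample divisor and an effective vertical divisor.
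\end{construction}

\begin{lemma}\label{lem:extend}
Let $\pi$ be a logarithmic bivector on $X$ whose value at $p$ lies in $\wedge^2\bbC^n$. Then $\pi$ defines an $R$-bilinear Poisson bracket on $\cO_Y$, whose Hamiltonian derivations preserve each component of $E$.
\end{lemma}
\begin{proof}
By normality it suffices to prove that $\pi$ is regular at the generic points of $Y_0$. We may assume $\pi\ne0$, and we may extend $K$. By semistable reduction and the minimal model program, $(Y,E+Y_0)$ then has a $\bbQ$-factorial dlt modification $Y'$ with reduced special fiber, which is an isomorphism near $p\in X$. As explained above, $Y'$ is snc along the $1$-strata of $Y'_0$, and at the codimension one points of each component of $Y'_0$.

Let $b$ be the least integer such that $t^b\pi$ is regular along $Y'_0$. Then $t^b\pi$ restricts to a non-zero logarithmic bivector on some component of $Y'_0$. By Lemma \ref{lem:forms}(2) it is non-zero at some $0$-stratum. The relative logarithmic tangent bundle is trivial on each $1$-stratum of $Y'_0$, and the union of these is connected. So $t^b\pi$ is non-zero at the specialization of $p$. The value of $\pi$ at $p$ is a non-zero constant, hence $b=0$.
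\end{proof}

\section{Twistor deformations of stable models}\label{sec:twistor}

We keep the setting of Lemma \ref{lem:extend}. A \emph{frame} is a choice of non-zero vectors in the $n$ lines $\cO(E_i)|_p$ with $p\in E_i$. Let $c=\sum c_l[M_l]\in\Pic(X)\otimes\bbC$, and let $g^l_{ab}$ be transition functions for $M_l$. The vector fields
\begin{equation}\label{eq:cocycle}
\xi_{ab}=\sum_lc_l\,\{g^l_{ab},\,\cdot\,\}/g^l_{ab}
\end{equation}
have value zero at $p$. They therefore define a first order deformation of the framed pair, which depends only on $c$ and lifts $\pi^\sharp c$. We call it the \emph{twistor class} $\xi(c)\in H^1(X,T_X(-\log E)\otimes I_p)$.

\begin{definition}
Let $O$ be a discrete valuation ring. A \emph{good model} over $O$ of a polarized maximal pair is a flat projective model $(Z,E)$, with a divisorial extension of $L$, such that:
\begin{enumerate}
\item the special fiber $Z_0$ is integral, $(Z,E+Z_0)$ is dlt, and $\Omega$ generates $\omega_{Z/O}(E)$;
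\item $(Z,E)$ is snc over $O$ along the closures of the $1$-strata;
\item some section of $L$ vanishes nowhere on the closures of the $0$-strata.
\end{enumerate}
These conditions are preserved by extensions of $O$.
\end{definition}

Write $D=\Spec R[[u]]$ and $D^\circ=\{t\neq0\}\subset D$.

\begin{proposition}\label{prop:twistor}
For each $c$ there is a flat projective deformation $(\cY,\cE)\to D$ of $(Y,E)$ with the following properties.
\begin{enumerate}
\item The form $\Omega$, the bivector $\pi$ (with the same value at $p$) and all Weil divisor classes extend to $\cY$. A frame of $X$ extends over $D^\circ$ in such a way that the Kodaira-Spencer class of $\partial_u$ is $\xi(c)$ over all of $D^\circ$.
\item Let $\cL$ be the extension of $\cO_Y(\Theta)$. Then $\cN=H^0(\cY,\cL)$ is free over $R[[u]]$, and $\cN/u\cN=N(s)$. For every lift $\tilde s\in\cN$ of $s$, the ample model of $(\cY,\cE+\epsilon\{\tilde s=0\})$ is a stable family over $D$.
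\item The localization of $\cY$ at any height one prime $\mathfrak p\ne(t)$ of $R[[u]]$ is a good model.
\end{enumerate}
\end{proposition}

We call $\cY$ the \emph{twistor family} in the direction $c$.

\begin{proof}
Since $Y$ is $\bbQ$-factorial, we may take the $M_l$ to be line bundles on $Y$. Choose an affine cover $\{U_a\}$ trivializing them. We glue the trivial deformations of the $U_a$ by automorphisms $\varphi_{ab}\equiv\mathrm{id}\bmod u$ that preserve the bracket, $\Omega$ and each $E_i$. Denote by $\partial_a$ the derivation $\partial_u$ in the chart $U_a$.

Suppose that the gluing is constructed modulo $u^{m+1}$. As $H^2(Y,\cO_Y)=0$, the $M_l$ extend to this order, compatibly with their previous extensions. So \eqref{eq:cocycle} is a cocycle modulo $u^{m+1}$. The condition
\[\partial_b-\partial_a=\xi_{ab}\pmod{u^{m+1}}\]
is a differential equation in $u$, which determines $\varphi_{ab}$ modulo $u^{m+2}$. Its solution is a Hamiltonian flow, so it preserves the required structures. Since $\xi$ is a cocycle, $\varphi_{ab}\varphi_{bd}\varphi_{da}$ has zero $u$-derivative modulo $u^{m+1}$. Hence it is the identity modulo $u^{m+2}$. This gives a formal deformation. An ample line bundle extends, so the deformation is algebraizable.

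A divisorial sheaf on $Y$ is locally an eigensheaf of a quasi-\'etale cyclic cover, and derivations lift to that cover. So the $\varphi_{ab}$ lift to the constant extensions of the sheaf, uniquely up to units. The obstructions to gluing lie in $H^2(Y,\cO_Y)=0$. We extend the frame so that it is constant in a chart containing the closure of $p$. This proves (1).

By \eqref{eq:vanishing}, each $H^0(\cY,\cL^{[m]})$ is free, with reduction $H^0(Y,\cO_Y(m\Theta))$. Thus $\cL$ is semiample, and its ample model is a flat deformation of $Y^c$. On it, $K+\cE$ is trivial and $\{\tilde s=0\}$ is $\bbQ$-Cartier and ample. By inversion of adjunction, the boundary $\cE+\epsilon\{\tilde s=0\}+\{tu=0\}$ is log canonical. Over a regular base this is equivalent to local stability \cite[Theorem 4.54]{Ko23}, which proves (2).

For (3), note that $(\cY,\cE)$ is formally isomorphic to $(Y,E)\times\mathbb A^1$ at its closed points, so it is dlt. By Grothendieck's existence theorem, $\partial_u$ lifts locally to derivations of $\cY$ preserving the $\cE_i$. By Weierstrass preparation, $\partial_u$ is transverse to $\mathfrak p$. Exponentiating a lift shows that $(\cY,\cE)$ is formally a product at each point of the fiber over $\mathfrak p$. Hence this fiber is normal and dlt.

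The intersection of the non-snc locus with the $1$-strata is preserved by the lifts of $\partial_u$, and it misses the generic fiber. So it also misses the fiber over $\mathfrak p$. Finally, $\Theta$ is disjoint from the closures of the $0$-strata in $Y$, by stability. The same then holds for $\{\tilde s=0\}$ in $\cY$.
\end{proof}

\section{The period torus}\label{sec:torus}

In this section we show that the marked pairs are birationally parametrized by a torus, on which the twistor families act by translation.

\subsection{Framed pairs}

Let $\oQ\subset\SP$ be an irreducible closed subvariety whose generic member is a maximal pair with a Cartier divisor $\Theta$. Consider the polarized pairs $(X,E,L=\cO(\Theta))$ underlying its general members. Equip them with a labeling of the strata, a basis of $\Pic(X)$, and a frame at $p$.

Such an object has no automorphisms. Indeed, by Lemma \ref{lem:forms}(2) the linear algebraic group $\operatorname{Aut}(X,E,L)$ has no unipotent subgroups. So the stabilizer of $p$ is reductive, and it acts faithfully on $T_pX$.

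Let $\cM$ be an irreducible component of the resulting fine moduli space. The torus $H=\Gm^n$ acts on $\cM$ by scaling frames. We shrink $\cM$, keeping it $H$-invariant, so that it is smooth and the family has a simultaneous log resolution. We trivialize $L$ along $p$, and put
\[F=\bbC(\cM)^H.\]

The value at $p$ of a logarithmic $j$-form is given by iterated residues. These come from a morphism of variations of mixed Hodge structure $H^j(U)\to\bbQ(-j)^{\binom nj}$. By strictness, the space of values is constant over $\cM$. By Lemma \ref{lem:forms}(2), each possible value of a bivector is attained by a unique relative bivector. We call these relative bivectors \emph{constant}.

\begin{assumption}\label{ass}
There is a constant bivector $\pi$ such that:
\begin{enumerate}
\item on a general fiber, the restriction to $X^\circ$ of each Kodaira-Spencer class of the unframed family has the form $\pi^\sharp c$;
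\item for any twistor family of the generic pair, its generic fiber, together with any divisor in $|L|$ missing the $0$-strata, is a point of $\oQ$.
\end{enumerate}
\end{assumption}

\begin{lemma}\label{lem:cases}
Assumption \ref{ass} holds in the settings of Theorems \ref{thm:smooth} and \ref{thm:dlt}.
\end{lemma}
\begin{proof}
Consider Theorem \ref{thm:smooth}. Deformations of $(X,E)$ are unobstructed \cite{KKP}, and $H^2(\cO_X)=H^1(L)=0$, so $Q$ is irreducible. The Picard group and the logarithmic Hodge numbers are deformation invariant, so the hypothesis passes to a general member. This gives (1), and (2) holds because $Q$ is a connected component. In the log symplectic case, take $\pi$ inverse to the symplectic form. Then $\pi^\sharp$ is the map $H^1(\Omega^1_X)\to H^1(\Omega_X^1(\log E))$, which is surjective because $H^1(\cO_{E_i})=0$.

Now consider Theorem \ref{thm:dlt}. Choose a constant bivector $\pi$ with non-degenerate value at $p$. Its top power is a non-zero multiple of $\Omega^{-1}$, so $\pi$ is inverse to a log symplectic form $\sigma$.

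We claim that $\Gr_F^1H^2(U)$ is spanned by divisor classes. The links of rational surface singularities are rational homology spheres, so $H^2(X^\circ,\bbQ)=IH^2(X,\bbQ)$. This is a summand of $H^2$ of a resolution, and is spanned by divisors. Likewise $H^1(E_i\cap X^\circ,\bbQ)=IH^1(E_i,\bbQ)=0$. By the residue spectral sequence, the cokernel of $H^2(X^\circ)\to H^2(U)$ therefore has type $(2,2)$, and the claim follows. On a log resolution, contracting a Kodaira-Spencer class with $\sigma$ gives an element of $\Gr_F^1H^2(U)$. Restricting to $X^\circ$ and applying $\pi$ gives (1).

The generic fiber of a twistor family is dlt and log symplectic, and has a $0$-stratum. Hamiltonian fields lift to a functorial resolution, so the family has a simultaneous resolution over $K[[u]]$. Thus the rank of the class group is unchanged. As all line bundles extend, the generic fiber is geometrically $\bbQ$-factorial. Together with the generic member of $|L|$, it specializes to the generic point of $\oQ$. The maximality of $\oQ$ gives (2).
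\end{proof}

From now on Assumption \ref{ass} is in force. By (2), the twistor family of a $K$-point of $\cM$ lying over $\Spec F$ has generic fiber a point of $\cM$, again lying over $\Spec F$. By Proposition \ref{prop:twistor}(1), these families are tangent to an $H$-invariant rational vector field on $\cM$ with Kodaira-Spencer class $\xi(c)$. We denote this vector field by $\xi_c$. It is linear in $c$.

\subsection{Periods}

\begin{proposition}\label{prop:torus}
The field $F$ is the function field of a torus $T$. There is a linear surjection $\lambda\colon\Pic(X)\otimes\bbC\to\Lie T$ such that $\xi_c$ induces the invariant vector field $\lambda(c)$. Consequently, the twistor family of a point over $x\in T(K)$ lies over $x\,e^{u\lambda(c)}$.
\end{proposition}
\begin{proof}
We have $F^nH^n(U)=\bbC\Omega$, and $\Omega$ has non-zero image in $\Gr^W_{2n}$. It follows that $\Gr^W_{2n}=\bbQ(-n)$, that $\Gr^W_{2n-1}=0$, and that $\Gr^W_{2n-2}$ has type $(n-1,n-1)$. In particular $\Gr^W_{2n-2}$ has finite monodromy over $\cM$. Let $\Lambda$ be its lattice of coinvariants, modulo torsion.

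Then $H^n(U)$ gives an extension of $\bbZ(-n)$ by $\Lambda(1-n)$. It is classified by an $H$-invariant map
\[\rho\colon\cM\longrightarrow\Lambda\otimes\Gm,\]
which is algebraic because geometric variations are admissible \cite{SZ}. Up to a constant factor, $\dlog\rho$ is the image of $\nabla\Omega$ in $\Lambda_\bbC$.

Put $\alpha=\iota_\pi\Omega$, and consider a tangent vector with Kodaira-Spencer class $\pi^\sharp c$. The corresponding deformation of $(U,\Omega)$ is glued by the volume preserving fields \eqref{eq:cocycle}. So the derivative of $[\Omega]$ is represented by the cocycle $\iota_{\xi_{ab}}\Omega$, and it equals $\pm c_1(c)\cup[\alpha]$. The image of this class in $\Gr^W_{2n-2}$ is flat. Thus $\dlog\rho$ takes on this vector a constant value $\lambda(c)\in\Lambda_\bbC$.

We claim that $\lambda(c)=0$ implies $\pi^\sharp c=0$ on $X^\circ$. By Lemma \ref{lem:forms}(2), $F^{n-2}H^{n-2}(U)$ injects into $\Gr^W_{2n-4}$. So $[\alpha]$ lies in the piece $I^{n-2,n-2}$ of Deligne's bigrading, and $c_1(c)\cup[\alpha]\in I^{n-1,n-1}$. This piece injects into $\Gr^W_{2n-2}$, whose monodromy invariants inject into $\Lambda_\bbC$. So $\lambda(c)=0$ gives $c_1(c)\cup[\alpha]=0$. Passing to $\Gr_F^{n-1}$ and restricting to $X^\circ$ proves the claim.

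Hence the family of pairs is isotrivial along the fibers of $\rho$, and a general fiber is a finite union of $H$-orbits. Moreover, the image of $\dlog\rho$ is the constant subspace $\operatorname{im}\lambda$. So, after a translation, $\rho$ dominates a subtorus $T_1$ with Lie algebra $\operatorname{im}\lambda$, and $F$ is finite over $\bbC(T_1)$. Let $T$ be the normalization of $T_1$ in $F$.

Let $w\subset T$ be a prime divisor, with ramification index $e$, and let $f$ be an equation of its image in $T_1$. Choose $R$ dominating $\cO_{T,w}$, a frame of the corresponding pair over $K$, and a model of a general section. Choose $c$ with $\lambda(c)$ transverse to $\{f=0\}$. The twistor family has period $\rho\cdot e^{u\lambda(c)}$, which is a morphism $D\to T_1$. It lifts generically to $T$, and therefore everywhere, since $D$ is normal. The closed point maps to the generic point of $w$. So the pullback of $f$ lies in $(t,u)^e$. On the other hand, its $u$-derivative is a unit. Thus $e=1$.

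By purity, $T\to T_1$ is finite \'etale. Hence $T$ is a torus.
\end{proof}

\subsection{The choice of a generic frame}

The generic fiber of $\cM\dashrightarrow T$ is a torsor under a split quotient torus $\overline H$ of $H$, so it has rational points. We need one which is compatible with all twistor families. Call $x\in T(K)$ \emph{dominant} if it maps to the generic point.

\begin{proposition}\label{prop:frame}
There is a framed pair $(X_F,E,L)$ over $F$ with the following property. Let $x\in T(K)$ be dominant, and let $\cY$ be a twistor family of $x^*X_F$ in the direction $c$. After its frame is rescaled by an element of $H(R[[u]])$ congruent to $1$ modulo $u$, the generic fiber of $\cY$ is the pullback of $X_F$ along $x\,e^{u\lambda(c)}$.
\end{proposition}
\begin{proof}
Choose an equivariant rational map $\cM\dashrightarrow\overline H\simeq\Gm^l$, and let $h$ be one of its coordinates. Then $\gamma_c=\xi_c(h)/h$ lies in $F$ and is linear in $c$.

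Let $w=\{f=0\}\subset T$ be a prime divisor, and suppose that $\lambda(c)$ is transverse to $w$. Take the twistor family used at the end of the previous proof. On $D$ the function $f$ generates a prime $\mathfrak p\ne(t)$, and $\gamma_c=\partial_uh/h$. So $\gamma_c$ has at most a simple pole along $w$, and
\[\frac{f\gamma_c}{\lambda(c)(f)}\bigg|_w=\operatorname{ord}_{\mathfrak p}h\in\bbZ.\]
At a general point of $w$, the left side is a ratio of linear functions of $c$. It takes only integer values, so it is a constant $n_w$. Only finitely many $n_w$ are non-zero, and $\bbC[T]$ is factorial. Dividing $h$ by a function with divisor $\sum n_ww$, we arrange that every $\gamma_c$ is regular on $T$.

Do this for each coordinate, and let $X_F$ be the point where all the coordinates equal $1$. On any twistor family of $x^*X_F$, the function $\partial_uh/h$ is regular on $D^\circ$. Since $\partial_u$ is transverse to every prime $\mathfrak p\ne(t)$, the function $h$ is a unit on $D^\circ$. It equals $1$ at $u=0$, so it lies in $1+uR[[u]]$. This group is divisible, so the resulting point of $\overline H(R[[u]])$ lifts to $H(R[[u]])$. We rescale the frame by the inverse of the lift.
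\end{proof}

\section{Theta functions over the period torus}\label{sec:theta}

Let $V_F=H^0(X_F,L)$ and $N=\dim_FV_F$. We first extend $V_F$ to a module $V$ over $\bbC[T]$, and then construct a basis of $V$. Fix a rational section of $L$. It identifies sections with rational functions, so that valuations can be evaluated on them. A basis $(b_i)$ over a valued field is \emph{orthogonal} for $v$ if $v(\sum a_ib_i)=\min_iv(a_ib_i)$ for all scalars $a_i$.

\subsection{The module of sections}

Call a good model \emph{framed} if the frame and the trivialization of $L$ at $p$ extend to it.

\begin{lemma}\label{lem:unique}
Two framed good models $Z,Z'$ over $O$ of the same framed pair have the same lattice of sections of $L$.
\end{lemma}
\begin{proof}
Let $C$ be a $1$-stratum with $0$-strata $q,q'$. A frame at $q$ determines a coordinate $z$ on $C$, with $z(q)=0$ and $z(q')=\infty$. For a line bundle $M$ of degree $d$ on $C$ we get an isomorphism $M_q\simeq M_{q'}$: extend a vector to a rational section with divisor $dq'$, multiply by $z^d$, and evaluate at $q'$. Applying this to $L$ and to the $\cO(E_i)$ transports the frame and the trivialization from $q$ to $q'$. Using fixed paths from $p$, we obtain trivializations of $L$ at all $0$-strata. They extend to both models, since the construction works over $O$.

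Let $s$ and $s'$ be sections on $Z$ and $Z'$ which vanish nowhere on the closures of the $0$-strata. Then $s'/s$ takes a value in $O^\times$ at each $0$-stratum. Let $v'$ be the valuation of $Z'_0$. It is a log canonical place of $(Z,E+Z_0)$, because $\Omega$ is a generator on both models. So $v'$ is monomial along a stratum of $Z_0$, and this stratum contains the specialization of a $0$-stratum $q$.

Expand $s'/s$ as a power series in local equations on $Z$ of the branches of $E$ at $q$. The coefficients have bounded denominators and the constant term is a unit, so $v'(s'/s)\le0$. For any section $s''$ on $Z$ we have $v'(s''/s)\ge0$, and hence $v'(s''/s')\ge0$. Thus $s''$ is regular on $Z'$. We conclude by symmetry.
\end{proof}

We also need to compare valuations over $K$ with valuations over $F$.

\begin{lemma}\label{lem:basechange}
Let $F\subset K$, and assume that $w=\val|_F$ is trivial or proportional to a divisorial valuation. Let $\eta$ be a non-zero rational top form on $T$, with a simple pole along $w$ if $w$ is non-trivial. Let $v$ be the valuation of a component of the special fiber of a model of a section, or of a good model, of $X_K$. Then:
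\begin{enumerate}
\item the restriction of $v$ to $F(X_F)$ is trivial, or is proportional to a divisorial valuation along which $\Omega\wedge\eta$ has a simple pole;
\item $V_F$ has a basis orthogonal for $v$, and every such basis remains orthogonal over $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\widehat F$ be the completion of $F$. Take an snc model of a log resolution of $X_F$ over the valuation ring of $w$. Its normalized base change to a suitable finite Galois extension $F'/\widehat F$ is toroidal, with reduced special fiber and geometrically irreducible strata. Extend $K$ so that it contains $F'$. The further base change to $R$ is toroidal, with the same polyhedral complex.

On this model $\Omega$ has at most logarithmic poles, since it has log discrepancy $\ge0$ along every divisorial valuation over $R$. As its log discrepancy along $v$ is zero, $v$ is a toroidal valuation, with rational weights, centered outside the zeros of $\Omega$. This gives (1). The function fields of the strata over $F'$ are linearly disjoint from $k$, so a basis which is orthogonal over $F'$ remains so over $K$.

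It remains to descend from $F'$ to $\widehat F$. The valuations of log discrepancy zero form a subcomplex, which is the complex of a dlt model up to subdivision. By the facts on $0$- and $1$-strata in Section \ref{sec:models}, this complex is pure of dimension $n$ and connected in codimension one, and each $(n-1)$-cell lies in at most two $n$-cells. The group $G=\operatorname{Gal}(F'/\widehat F)$ fixes the $n$-cell of $p$ pointwise. It therefore fixes every cell pointwise, and so it fixes $v$.

The residue characteristic is zero, so $G$ acts faithfully on the associated graded field of $F'$. By Hilbert's Theorem 90, the associated graded of $(V_F\otimes F',v)$ has a homogeneous $G$-invariant basis. By averaging and approximation, this lifts to a basis of $V_F$ which is orthogonal over $F'$. Hence the norm on $V_F\otimes K$ is the base change of the norm on $V_F$, which proves (2).
\end{proof}

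Let $\tau_1,\dots,\tau_r$ be coordinates on $T$. Put
\[\widetilde\Omega=\Omega\wedge\dlog\tau_1\wedge\dots\wedge\dlog\tau_r,\]
a top form on the field $F(X_F)$ over $\bbC$.

\begin{construction}\label{con:V}
For each prime divisor $w\subset T$, choose a framed good model of $X_F$ over a discrete valuation ring dominating $\cO_{T,w}$ with ramification index one. For all but finitely many $w$ we obtain it by spreading out $X_F$. For the others, we localize a twistor family transverse to $w$, using Propositions \ref{prop:twistor}(3) and \ref{prop:frame}.

Let $v_w$ be the valuation of its special fiber, restricted to $F(X_F)$. By Lemma \ref{lem:basechange}, $v_w$ is divisorial, $\widetilde\Omega$ has order zero along it, and the lattice of sections of the model is the base change of an $\cO_{T,w}$-lattice
\[V_w=\{s\in V_F\mid v_w(s)\ge e_w\},\qquad e_w\in\bbZ.\]
Put $V=\bigcap_wV_w$. This is a finitely generated reflexive $\bbC[T]$-module, with localizations $V_w$.

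Suppose now that $O$ is any discrete valuation ring dominating the local ring of $T$ at a point of codimension at most one. Applying Lemma \ref{lem:unique} over a common extension gives
\begin{equation}\label{eq:V}
H^0(Z,L)=V\otimes O\qquad\text{for every framed good model $Z$ of $X_F$ over $O$.}
\end{equation}
\end{construction}

\subsection{A valuatively independent basis}

Let $\cV$ be the set of divisorial valuations of $F(X_F)$ over $\bbC$ along which $\widetilde\Omega$ has a simple pole.

\begin{theorem}\label{thm:theta}
The $\bbC[T]$-module $V$ has a basis $\theta_1,\dots,\theta_N$ which, as a basis of $V_F$, is orthogonal for every $v\in\cV$.
\end{theorem}

For a function $\varphi\colon\cV\to\bbZ$, let $V(\varphi)=\{s\in V\mid v(s)\ge\varphi(v)\text{ for all }v\in\cV\}$. By Construction \ref{con:model} and Lemma \ref{lem:basechange}, each boundary divisor of a toric compactification of $T$ lies under some $v\in\cV$, and the inequality for $v$ defines a lattice along that divisor. So $V(\varphi)$ consists of sections of a coherent sheaf on the compactification, and is finite dimensional over $\bbC$.

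\begin{lemma}\label{lem:finite}
The space $V(\varphi)$ has a $\bbC$-basis which is orthogonal for every $v\in\cV$.
\end{lemma}
\begin{proof}
The bases orthogonal for one valuation form a Zariski closed set. So it suffices to treat finitely many valuations $v_1,\dots,v_m$. We may assume that the inequalities for these already cut out $V(\varphi)$ in $V$. For $a\in\bbZ^m$ put $V^a=\{s\in V(\varphi)\mid v_i(s)\ge a_i\text{ for all }i\}$.

The Rees module $\bigoplus_aV^a$ is finitely generated over $\bbC[y_1,\dots,y_m]$, where $y_i$ acts by the inclusions $V^{a+e_i}\subset V^a$. If it is free, a homogeneous basis of it is the desired basis. It is free if $y_1,\dots,y_m$ is a regular sequence on it, that is, if
\begin{equation}\label{eq:regular}
V^{a+e_j}\cap\sum_{i<j}V^{a+e_i}=\sum_{i<j}V^{a+e_i+e_j}\qquad\text{for all }a,j.
\end{equation}

Let $s=\sum_{i<j}s_i$, with $s\in V^{a+e_j}$ and $s_i\in V^{a+e_i}$. Choose a smooth complex projective model $W$ of $F(X_F)$ on which the prime divisors of $X_F$, the $v_w$ and the $v_i$ all appear. We call these divisors \emph{relevant}. All but finitely many prime divisors of $W$ are relevant. The spaces $V^a$ are defined by inequalities along the relevant divisors, and along each of them $\widetilde\Omega$ has order $0$ or $-1$.

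Spread out, and reduce to a perfect field of large characteristic $\ell$. Let $C$ be the Cartier operator on top forms \cite[\S1.3]{BK}, and define $\psi(g)=C(g\widetilde\Omega)/\widetilde\Omega$. Then $\psi$ is additive and $\psi(g_1^\ell g_2)=g_1\psi(g_2)$. If $\widetilde\Omega$ has order $A-1$ along a divisor $v$, the local formula for $C$ gives
\begin{equation}\label{eq:cartier}
v(\psi(g))+A\ge\big(v(g)+A\big)/\ell.
\end{equation}
In particular $\psi(1)$ has no poles on the reduction of $X_F$, so it is a rational function on $T$. The operator $C$ commutes with the iterated residue along $p$, and it fixes $\bigwedge\dlog\tau_i$. Hence $\psi(1)=1$, and
\[s=\psi(s^\ell)=\sum_{i<j}\psi(s^{\ell-1}s_i).\]

We have $v_i(s^{\ell-1}s_i)>\ell a_i$ and $v_j(s^{\ell-1}s_i)>\ell a_j$. By \eqref{eq:cartier} with $A\in\{0,1\}$, the $i$-th summand satisfies all the inequalities defining $V^{a+e_i+e_j}$. Its poles along the remaining divisors are bounded independently of $\ell$, again by \eqref{eq:cartier}. So there are divisors $G_i$ on $W$, independent of $\ell$, such that $H^0(W,G_i)\subset V^{a+e_i+e_j}$, and such that $s\in\sum_iH^0(W,G_i)$ holds in all sufficiently general reductions. By generic base change it holds over $\bbC$. This proves \eqref{eq:regular}.
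\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
For $s\ne0$, let $s^\trop$ be the function $v\mapsto v(s)$ on $\cV$. Let $V(\varphi)^+$ be the span of the $s\in V(\varphi)$ with $s^\trop\ne\varphi$. For each $\varphi$, choose a set $B_\varphi\subset V(\varphi)$ lifting a basis of $V(\varphi)/V(\varphi)^+$. Multiplication by the characters of $T$ translates the functions $\varphi$ freely, so these choices can be made equivariantly.

Fix $\varphi_0$, and let $B'$ be a basis of $V(\varphi_0)$ as in Lemma \ref{lem:finite}. For $\varphi\ge\varphi_0$, the space $V(\varphi)$ is spanned by the $b\in B'$ with $b^\trop\ge\varphi$, and $V(\varphi)^+$ is spanned by those among them with $b^\trop\neq\varphi$. So $\bigcup_{\varphi\ge\varphi_0}B_\varphi$ is obtained from $B'$ by a block triangular change of basis which preserves the functions $b^\trop$. It is therefore also a basis of $V(\varphi_0)$ orthogonal for all $v$.

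Hence $\bigcup_\varphi B_\varphi$ is a $\bbC$-basis of $V$ which is orthogonal for all $v\in\cV$ and is permuted freely by the characters. Let the $\theta_i$ be representatives of the orbits. They form a $\bbC[T]$-basis with the required property.
\end{proof}

\section{Extension over a complete toric variety}\label{sec:extension}

We now combine the theta functions with the twistor families.

\begin{notation}\label{nota:flow}
Let $x$ be a dominant $K$-point of a torus, and let $\nu$ be a cocharacter. Write $x^\nu$ for $x\,e^{u\nu}$, regarded as a point over $k'(\!(t)\!)$, where $k'$ is an algebraic closure of $k(\!(u)\!)$. It is dominant, and $\val x^\nu=\val x$. We use two elementary facts.
\begin{enumerate}
\item The map $x\,e^{u\nu}$ sends every point of $D^\circ$ to a point of codimension at most one. Indeed, its composition with the quotient by $\nu(\Gm)$ has image the generic point.
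\item Apply this operation successively to a basis of cocharacters. The resulting point induces the monomial valuation with weight $\val x$. Indeed, the functions $\exp\langle m,\sum u_j\nu_j\rangle$, for distinct characters $m$, are linearly independent over $k$.
\end{enumerate}
\end{notation}

\subsection{Theta functions on stable models}

\begin{proposition}\label{prop:diagonal}
Let $x\in T(K)$ be dominant, and let $s$ be a section of $L$ on $x^*X_F$ with a model over $R$. Then $N(s)$ has a basis of the form $t^{b_1}\theta_1,\dots,t^{b_N}\theta_N$. If $\lambda(c)$ is a cocharacter, the same elements form a basis of the module $\cN$ of the twistor family in the direction $c$.
\end{proposition}

Here we view $\cN$ inside the pullback of $V_F$. To do so we use Proposition \ref{prop:frame}, together with a trivialization of $\cL$ along $p$ over $D^\circ$ extending the given one at $u=0$.

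\begin{proof}
Say that $x$ is \emph{diagonal} if the first assertion holds for all $s$, over all finite extensions of $K$. If $x$ induces a monomial valuation on $F$, then it is diagonal. Indeed, $N(s)$ is defined by inequalities along the components of $Y_0$, and the $\theta_i$ are orthogonal for each of these by Lemma \ref{lem:basechange} and Theorem \ref{thm:theta}.

Next suppose that $x^\nu$ is diagonal, where $\nu=\lambda(c)$. Choose a lift $\tilde s\in\cN$ of $s$. By Proposition \ref{prop:twistor}(2), the base change of $\cN$ to $k'[[t]]$ is $N(\tilde s)$. So there are integers $b_i$ such that the $t^{b_i}\theta_i$ form a basis of $\cN$ at the prime $(t)$. They also form a basis at every other height one prime, by Proposition \ref{prop:twistor}(3), equation \eqref{eq:V} and Notation \ref{nota:flow}(1). Since $\cN$ is free and $R[[u]]$ is normal, they form a basis of $\cN$. Reducing modulo $u$ shows that $x$ is diagonal.

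By Notation \ref{nota:flow}(2) and descending induction, every dominant $x$ is diagonal. The previous paragraph then proves the second assertion as well.
\end{proof}

\subsection{Proof of the main theorem}

Let $\bbT=T\times\Gm^N$. Define $\Phi\colon\bbT\dashrightarrow\oQ$ by sending $(\tau,a)$ to the pair $X_\tau$ with the divisor $\{\sum a_i\theta_i=0\}$. By Assumption \ref{ass}(2) this map lands in $\oQ$, and it is dominant by the definition of $\cM$.

Embed $\oQ$ in a projective space and write $\Phi=[f_0:\dots:f_d]$, where the $f_j$ are Laurent polynomials without common factor. Let $\Delta$ be the convex hull of the exponents occurring in the $f_j$. Let $\TV(\Delta)$ be the associated projective toric variety, whose torus is a quotient of $\bbT$.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, the map $\Phi$ factors through a finite surjective morphism $\TV(\Delta)\to\oQ$.
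\end{theorem}
\begin{proof}
For a dominant point $y=(x,a)\in\bbT(K)$, put $\mu(y)=\min_j\val f_j(y)$. We claim that
\begin{equation}\label{eq:mu}
\mu(y)=\min_{m\in\Delta}\langle m,\val y\rangle.
\end{equation}
This is clear when $y$ induces a monomial valuation. By Notation \ref{nota:flow}(2), it suffices to show that $\mu(y)=\mu(y^\nu)$ for every cocharacter $\nu=(\nu_0,\nu_1,\dots,\nu_N)$ of $T\times\Gm^N$.

Extend $K$ so that $s=\sum a_i\theta_i$ has a model. Take its twistor family in a direction $c$ with $\lambda(c)=\nu_0$. Since $s\in N(s)$, Proposition \ref{prop:diagonal} gives $\val a_i\ge b_i$ for all $i$. It follows that
\[\tilde s=\sum_ia_ie^{u\nu_i}\theta_i\]
belongs to $\cN$ and lifts $s$. By Proposition \ref{prop:twistor}(2), the rational map $\Phi(y\,e^{u\nu})$ is therefore a morphism on all of $D$.

So we can write $f_j(y\,e^{u\nu})=g\,g_j$, where the $g_j$ generate the unit ideal of $R[[u]]$, and $g\in R[[u]][1/t]$. The common zero locus of the $f_j$ has codimension at least two in $\bbT$. By Notation \ref{nota:flow}(1), $g$ has no zeros on $D^\circ$. Thus $g$ is a power of $t$ times a unit of $R[[u]]$. Its exponent equals both $\mu(y)$ and $\mu(y^\nu)$, which proves \eqref{eq:mu}.

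The $f_j$ are sections of the ample line bundle on $\TV(\Delta)$ given by $\Delta$. Suppose that they have a common zero. Choose a dominant $y\in\bbT(\bbC(\!(t)\!))$ whose image specializes to that zero. Then $\mu(y)$ exceeds the right side of \eqref{eq:mu}, a contradiction. So the $f_j$ define a morphism $\TV(\Delta)\to\oQ$. It is finite because the pullback of $\cO(1)$ is ample, and surjective because $\Phi$ is dominant.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:smooth} and \ref{thm:dlt}]
The finite toric covers are given by Lemma \ref{lem:cases} and Theorem \ref{thm:main}. In the smooth case, the family over a dense open subset of $\bbT$ also defines a dominant rational map to $Q$. So $Q$ is unirational.
\end{proof}

\end{document}
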